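\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\sg}{\mathsf g}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\R}{\mathcal R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\se}{\mathsf e}
\newcommand{\sS}{\mathsf S}
\newcommand{\sY}{\mathsf Y}
\newcommand{\la}{\langle}
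\newcommand{\ra}{\rangle}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Langlands duality for simple modules]
{Langlands duality for simple modules over quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra with lacing number $r>1$. Frenkel and Hernandez
conjectured that every simple finite-dimensional $U_q(\widehat\g)$-module, whose highest
monomial lies in a certain natural sublattice, has a Langlands dual module over the twisted
algebra $U_t({}^L\widehat\g)$. We prove this in all types. The dual module is simple and
explicit, and the interpolating character has non-negative coefficients. We also show that
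the uniqueness clause of the conjecture is false. The main step applies to all
finite-dimensional modules: the part of the $q$-character supported on this sublattice
becomes, at $q=\exp(\pi\sqrt{-1}/r)$, the character of a module over the quantum loop
algebra of the unfolded Dynkin diagram.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a simple Lie algebra of type $B,C,F$ or $G$, let $r$ be its lacing number,
and set $\epsilon=\exp(\pi\sqrt{-1}/r)$. Two quantum affine algebras are attached to $\g$:
the untwisted algebra $U_q(\widehat\g)$ and its Langlands dual $U_t({}^L\widehat\g)$, which is
twisted. Frenkel and Reshetikhin~\cite{FR1} predicted that their Grothendieck rings arise
from one deformed $\mathcal W$-algebra, in the limits $t\to1$ and $q\to\epsilon$.

In~\cite{FH}, Frenkel and Hernandez turned this into a statement about individual modules.
They introduced a subring $\Y'_q$ of the target ring of $q$-characters, in which the variables
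at short nodes come in groups of $r$. Their main conjecture~\cite[Section 3.4]{FH} concerns the
simple modules $L(M)$ with highest monomial $M\in\Y'_q$, and has two parts:

-- there is an \emph{interpolating $(q,t)$-character}, which specializes to the $q$-character of
$L(M)$ at $t=1$, and to the twisted character of a $U_t({}^L\widehat\g)$-module $V^L$ at $q=\epsilon$;

-- if $L(M)$ is prime, then $V^L$ is unique up to a shift of the spectral parameter.

\noindent
The existence was established in~\cite{FH} for Kirillov--Reshetikhin modules and their simple tensor
products. Guo, Li and Wang~\cite{GLW} found Langlands duals of the snake modules in type $B$.
The analogous duality for $U_q(\g)$ follows from the quantum Frobenius map, see~\cite{L,Mc}.
In the affine case, that map only produces modules over the classical twisted loop algebra,
and these need not admit a quantization.

\medskip
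Here we settle both parts of the conjecture. We prove the existence for all $M\in\Y'_q$ in all
types (Theorem~\ref{duality}), and we disprove the uniqueness (Proposition~\ref{nonunique}).
Our interpolating characters have non-negative coefficients. This is the real content of
the statement, since with arbitrary integer coefficients the existence is formal, see Remark~\ref{formal}.

Both results follow from Theorem~\ref{main}. Let $\sg$ be the simply laced Lie algebra of type
$A_{2n-1}$, $D_{n+1}$, $E_6$, $D_4$ for $\g$ of type $B_n$, $C_n$, $F_4$, $G_2$, respectively. Given a
$q$-character, keep only its monomials from $\Y'_q$ and set $q=\epsilon$. Theorem~\ref{main}
says that, for an \emph{arbitrary} simple module,
  $$\text{the result is the character of a finite-dimensional } U_t(L\sg)\text{-module}.$$

There are two further conjectures in~\cite{FH}, on ordinary characters. We obtain
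\cite[Conjecture 2.2]{FH} for all $L(M)$ with $M\in\Y'_q$, but not for other highest monomials.
Theorem~\ref{main} is the $q$-character counterpart of~\cite[Conjecture 2.4]{FH}; we do not prove
the latter as stated.

\medskip
Our starting point is an idea of Bershtein and Tsymbaliuk~\cite{BT}, which extends that
of~\cite{GTL}. One expands the currents of a quantum loop algebra at each point of an orbit of
spectral parameters. These points are organized by a covering of the Dynkin diagram, and a
square-root twist removes the non-singular part of the structure functions. For $U_q(L\g)$, the
covering is the Dynkin diagram $\Delta$ of $\sg$. As a result, the simple characters of $U_q(L\g)$
and of $U_t(L\sg)$ are given by the same rule, applied to two periodic words in the alphabet $\Delta$.
The second word is a subword of the first. We delete the extra letters one at a time. Each
deletion preserves positivity, and the infinite periodic composition of all of them does not change
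the quantity in Theorem~\ref{main}.

Several other known ideas enter the proof. The residue formula for $q$-characters is due to
Negu\c{t}~\cite{N1}. The link with KLR algebras goes back to~\cite{KTWWY,W}, and to~\cite{VV} in the
non-simply laced case. We need it for arbitrary words, so we give a direct proof. The moves on words
are those of Demazure weaves~\cite{CGGS}, and the wall-crossing operators are those of~\cite{KS}.
Lemma~\ref{invariance} is modeled on the invariance of constant terms under mutations~\cite{ACGK}.

Here is the plan of the paper.

$\bullet$
Section~\ref{sec basic} fixes the notation for words, $q$-characters and interpolating characters.

$\bullet$
Section~\ref{sec local} expresses simple $q$-characters through series that depend only on a word
and an integer vector.

$\bullet$
Section~\ref{sec main} states Theorem~\ref{main} and applies it to the conjecture.

$\bullet$
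Section~\ref{sec KLR} realizes the above series by simple modules over KLR algebras.

$\bullet$
Section~\ref{sec wall} constructs the deletion operators and proves Theorem~\ref{main}.


\section{Basic definitions and constructions}\label{sec basic}

Throughout the paper, $q,t\in\CC^\times$ are multiplicatively independent, and $\NN$ contains $0$.

\subsection{Words and gaps}
\

Let $\Gamma$ be a finite graph without loops or multiple edges. We write $\imath\sim\jmath$ for
adjacent vertices, and set $(\imath|\jmath)=2,-1,0$ if $\imath=\jmath$, $\imath\sim\jmath$, or neither.
A \emph{word} is a sequence $\bi=(\imath_k)$ of vertices, indexed by a finite or infinite interval
of $\ZZ$. We call $k$ a \emph{slot} and $\imath_k$ its \emph{letter}. If $k^+$ is the next slot with
the same letter, then $g=(k,k^+)$ is a \emph{gap} with the letter $\imath_k$. The set of gaps is $G(\bi)$.

Let $\ZZ^{\bi}$ be the free abelian group with a basis $\{e_k\}$. The \emph{content} is the linear map
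on $\ZZ^\bi$ given by $e_k\mapsto\imath_k$. Its kernel $Q_\bi$ has the basis $\gamma_g:=e_k-e_{k^+}$.
Let $Q^+_\bi$ be the $\NN$-span of this basis. The sum of the coordinates of an element of $Q^+_\bi$ is
its \emph{height}. We equip $\ZZ^\bi$ with the skew form
  $$\la e_k,e_l\ra:=\tfrac12\sgn(k-l)\,(\imath_k|\imath_l).$$
For $g=(k,k^+)$, we get
\begin{equation}\label{gap pairing}
  \la\gamma_g,e_l\ra=
  \begin{cases}
    -1 & \text{if } l=k \text{ or } l=k^+,\\
    1 & \text{if } k<l<k^+ \text{ and } \imath_l\sim\imath_k,\\
    0 & \text{otherwise}.
  \end{cases}
\end{equation}
In particular, $b_{gh}:=\la\gamma_g,\gamma_h\ra$ is a skew-symmetric integer matrix.

\subsection{The word of a quantum loop algebra}\label{sec word}
\

Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$. Set $d_i=1$ for the short nodes and $d_i=r$ for
the long ones. Only in this subsection and in Section~\ref{sec local}, we also allow $r=1$.
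Choose $\kappa_i\in\ZZ/2\ZZ$ such that $\kappa_i-\kappa_j\equiv\min(d_i,d_j)$ whenever $c_{ij}<0$.
There are two such choices. Consider
  $$\widehat I:=\{(i,p)\in I\times\ZZ\mid p\equiv\kappa_i \bmod 2\},\qquad
    \Delta:=\{(i,p\bmod 2d_i)\mid (i,p)\in\widehat I\}.$$
We join the classes of $(i,p)$ and $(j,p')$ in $\Delta$ if $c_{ij}<0$ and $p-p'$ is an odd multiple of
$\min(d_i,d_j)$. Thus, $\Delta$ has one vertex over each short node and $r$ vertices over each long
node. It is the Dynkin diagram of $\sg$.

Order $\widehat I$ first by $p$ and then by a fixed order on $I$, and number its elements by $\ZZ$.
The projection $\widehat I\to\Delta$ becomes a word, denoted by $\bff$. We write $Q=Q_\bff$ and
$Q^+=Q^+_\bff$.

\begin{prop}[{\cite{OS}, \cite[Section 3]{FO}}]\label{reduced}
Let $r>1$, and let $\ell$ be the length of the longest element $w_0$ of the Weyl group of $\sg$.
Then, any $\ell$ consecutive letters of $\bff$ form a reduced word for $w_0$.
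\end{prop}

In the language of~\cite{FO}, these letters are a compatible reading of a twisted Auslander--Reiten quiver.

Let $\M$ be the group of monomials $m=\prod_{k\in\widehat I}Y_k^{u_k(m)}$. For $\beta\in Q$ and a gap
$g=(k,k^+)$, set
\begin{equation}\label{monomials}
  y^\beta:=\prod_l Y_l^{\la\beta,e_l\ra},\qquad \nu_g(m)=\la\gamma_g,m\ra:=u_{k^+}(m)-u_k(m).
\end{equation}
The latter pairing extends to $Q\times\M$, and $\la\gamma,y^\beta\ra=\la\gamma,\beta\ra$.
The \emph{center} of the gap from $(i,p-d_i)$ to $(i,p+d_i)$ is $(i,p)$. By~(\ref{gap pairing}), the
monomial $y^{\gamma_g}$ of this gap is the usual $A_{i,q^p}^{-1}$ of~\cite{FR2}, where $Y_{i,p}=Y_{i,q^p}$.
The map $\beta\mapsto y^\beta$ is injective.

We view $Y_{i,p}$ as the loop weight with the $i$-th component $(q^{d_i}z-q^p)/(z-q^{p+d_i})$ and all other
components equal to $1$. If $g$ has the center $(i,p)$, then $\nu_g(m)$ is the order of the $i$-th component
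of $m$ at $z=q^p$. Let $L(m)$ be the simple module of highest loop weight $m\in\M$ over the quantum loop
algebra $U_q(L\g)$, and let $\chi_q(L(m))$ be its $q$-character. The weight spaces of $L(m)$ are
finite-dimensional. The module itself is finite-dimensional if and only if $m$ is \emph{dominant}, that is,
all $u_k(m)\geq0$.

\subsection{Balanced monomials}
\

Let $T$ be the shift $(i,p)\mapsto(i,p+2r)$, which is a period of $\bff$. Setting $q=\epsilon$ amounts to
identifying the slots in each $T$-orbit. A \emph{complete set} of slots (resp. gaps) with the letter $\imath$ is
a set of representatives of the $T$-orbits of such slots (resp. gaps). It has $r$ elements if $\imath$ lies
over a short node, and one element otherwise.

\begin{defn}
A monomial $m$ is \emph{balanced} if $\sum_{s\in\ZZ}u_{T^sk}(m)$ depends only on the letter $\imath$ of $k$.
We then denote this sum by $\bar u_\imath(m)$, and set $\wt(m):=\sum_\imath\bar u_\imath(m)\varpi_\imath$.
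\end{defn}

Here $\varpi_\imath$ and $\alpha_\imath$ denote the fundamental weights and the simple roots of $\sg$.
Equivalently, $m$ is balanced if
\begin{equation}\label{balanced}
  \sum_{s\in\ZZ}\la T^s\gamma,m\ra=0\quad\text{for all }\gamma\in Q.
\end{equation}
Define a linear map $\ct$ on $\ZZ[\M]$ by $\ct(m)=e^{\wt(m)}$ if $m$ is balanced, and $\ct(m)=0$ otherwise.

Let $\bar\beta$ be the class of $\beta\in Q$ in $Q/(T-1)Q$. For a slot $k$ with the letter $\imath$, the vector
$e_k-e_{Tk}$ is the sum of $\gamma_g$ over a complete set of gaps. We denote its class by $\bar\gamma_\imath$.
A telescoping sum gives $\sum_s\la e_k-e_{Tk},e_{T^sl}\ra=-(\imath_k|\imath_l)$. Hence:
\begin{equation}\label{root}
  \text{if }\bar\beta=\bar\gamma_\imath,\text{ then } y^\beta \text{ is balanced and }\wt(y^\beta)=-\alpha_\imath.
\end{equation}

Choose one $T$-orbit of slots for each letter, and call these slots \emph{retained}. This is a choice
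only at the short nodes. The retained slots form a subword $\bc$ of $\bff$, whose gaps are the pairs $(k,Tk)$.
Since $\Delta$ is a tree, there is an integer function $\xi$ on the retained slots such that
$\xi(l)=\xi(k)+1$ whenever $\imath_l\sim\imath_k$ and $k<l<Tk$.

Apply Section~\ref{sec word} to $U_t(L\sg)$, and denote the variables by $\sY_{\imath,n}$. The map
$k\mapsto(\imath_k,\xi(k))$ identifies the slots of $\bc$ with those of the word of $\sg$. It preserves the relative
order of equal or adjacent letters, hence, also the gaps and the skew form. For $m\in\M$, define
  $$m^\flat:=\prod_{k\ \mathrm{retained}}\sY_{\imath_k,\xi(k)}^{\,u_k(m)}.$$
If $m$ is balanced, then $m^\flat$ has the weight $\wt(m)$. Due to~(\ref{monomials}), for any $m$ we have
\begin{equation}\label{flat}
  \la e_k-e_{Tk},m\ra=u_{Tk}(m)-u_k(m)=\nu_{(k,Tk)}(m^\flat)\quad\text{for retained }k.
\end{equation}

\subsection{Interpolating characters}
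\

We recall the definitions of~\cite[Section 3]{FH}; for $r=3$, see~\cite[Section 5]{FH}.
Set $W_{i,a}=Y_{i,a}$ for long $i$, and $W_{i,a}=Y_{i,aq^{1-r}}Y_{i,aq^{3-r}}\cdots Y_{i,aq^{r-1}}$ for short $i$. Let
  $$\Y'_q:=\ZZ[W_{i,a}^{\pm1}]_{a\in q^\ZZ},\qquad
    \Y_{q,t}:=\ZZ[W_{i,a}^{\pm1},\alpha Y_{i,a}^{\pm1},\alpha]_{a\in q^\ZZ t^\ZZ}.$$
A Laurent polynomial in $x$ is divisible by $1+x+\cdots+x^{r-1}$ if and only if the sums of its coefficients over
the residue classes modulo $r$ are all equal. Therefore, $m\in\M$ lies in $\Y'_q$ if and only if it is balanced.

The ring $\Y_{q,t}$ has two specializations. The first one, $\Pi_q$, sets $t=1$ and $\alpha=1$. The second one,
$\Pi_t$, sets $q=\epsilon$ and $\alpha=0$, and identifies the $W_{i,a}$ with the variables of the twisted
$t$-characters $\chi^L_t$ of $U_t({}^L\widehat\g)$. One works modulo $\ker\Pi_q\cap\ker\Pi_t$, so that
$\alpha^2=\alpha$. Let $\wti A_{i,a}$ be obtained from $A_{i,a}$ by replacing the two factors
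$Y_{i,aq^{\pm d_i}}$ by $Y_{i,aq^{\pm d_i}t^{\pm1}}$.

Frenkel and Hernandez define subrings $\mathfrak K_i\ni\alpha$, and set $\mathfrak K=\bigcap_{i\in I}\mathfrak K_i$.
By~\cite[Lemma 3.9]{FH}, the rings $\bigcap_i\Pi_q(\mathfrak K_i)$ and $\bigcap_i\Pi_t(\mathfrak K_i)$ are the
images of $\chi_q$ and $\chi^L_t$. If $\Pi_q(\wti\chi)=\Pi_q(x)$ and $\Pi_t(\wti\chi)=\Pi_t(x')$, then
$\wti\chi=\alpha x+(1-\alpha)x'$. Thus,
\begin{equation}\label{K}
  \wti\chi\in\mathfrak K\ \Longleftrightarrow\
  \Pi_q(\wti\chi)\in\mathrm{Im}(\chi_q)\ \text{ and }\ \Pi_t(\wti\chi)\in\mathrm{Im}(\chi^L_t).
\end{equation}

\begin{defn}
Let $M\in\Y'_q$ be a dominant monomial, and let $V^L$ be a finite-dimensional $U_t({}^L\widehat\g)$-module.

\noindent
(a) An \emph{interpolating character} for $(L(M),V^L)$ is an element
$\wti\chi\in\mathfrak K\cap\wti M\cdot\ZZ[\wti A_{i,a}^{-1},\alpha]$ such that $\Pi_q(\wti\chi)=\chi_q(L(M))$ and
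$\Pi_t(\wti\chi)=\chi^L_t(V^L)$. Here $\wti M$ is a dominant monomial which is not a multiple of $\alpha$.
If $\wti\chi$ exists, then $V^L$ is \emph{Langlands dual} to $L(M)$.

\noindent
(b) We call $\wti\chi$ \emph{effective} if it is a sum of monomials $\wti M\prod\wti A_{i,a}^{-1}$, each of which
is either multiplied by $\alpha$, or lies in $\Y_{q,t}$ and is taken with the coefficient $1$.
\end{defn}

\begin{rem}\label{formal}
Part (a) is the definition of~\cite{FH}. Read literally, it allows the coefficient $1-\alpha$, and then~(\ref{K})
shows that it constrains only the highest monomial of a simple $V^L$. Effectiveness is what makes $V^L$ smaller
than $L(M)$, and it is needed for the deduction of~\cite[Conjecture 2.2]{FH} indicated in~\cite{FH}.
We prove the conjecture in this stronger form.
\end{rem}

The image under $\Pi_t$ of the product of $Y_{i,q^pt^n}$ over a complete set of slots $(i,p)$ with the letter
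$\imath$ is one of the variables of twisted characters. We denote it by $Z_{\imath,n}$. Up to a shift of the
spectral parameter, $\sY_{\imath,n}\mapsto Z_{\imath,n}$ is the \emph{folding map} of~\cite{H},
cf.~\cite[Lemma 3.8]{FH}. The next result is due to Negu\c{t} and Wang.

\begin{thm}[\cite{NW}]\label{folding}
For a dominant monomial $\mathsf m$ in the $\sY_{\imath,n}$, the folding map takes $\chi_t(L(\mathsf m))$ to the twisted
$t$-character of a simple $U_t({}^L\widehat\g)$-module $L^\sigma(\mathsf m)$.
\end{thm}


\section{Local data and their ranks}\label{sec local}

The aim of this section is to show that a simple $q$-character sees only the orders of the zeros and
poles of the structure functions.

\subsection{The series $\F^G_\nu$}
\

Let $G$ be a set, $(b_{gh})_{g,h\in G}$ a skew-symmetric integer matrix, and $\nu=(\nu_g)_{g\in G}$ an integer vector.
A \emph{local datum} of type $(b,\nu)$ is a collection
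  $$\theta_{gh}(z,w)\in(z-w)^{b_{gh}}\CC[[z,w]]^\times,\qquad \psi_g(z)\in z^{\nu_g}\CC[[z]]^\times$$
such that $\theta_{gh}(z,w)\theta_{hg}(w,z)=1$ and $\theta_{gg}(0,0)=-1$.

Let $\bv\in\NN^G$ have a finite sum $n$. Take one copy of $\CC[[z_1,\ldots,z_n]]$ for each sequence
$(g_1,\ldots,g_n)$ in which every $g$ occurs $v_g$ times. We define a bilinear form on the direct sum of these
copies. For $f$ and $f'$ in the copies labeled by $(g_a)$ and $(g'_a)$, set
\begin{multline}\label{pairing}
  (f',f):=\Res\Big(f'(z_1,\ldots,z_n)\prod_a\psi_{g'_a}(z_a)\\
  \times\sum_\sigma f(z_{\sigma(1)},\ldots,z_{\sigma(n)})
  \prod_{a<c,\ \sigma(a)<\sigma(c)}\theta_{g_cg_a}(z_{\sigma(c)},z_{\sigma(a)})\Big).
\end{multline}
The sum is over all $\sigma\in S_n$ with $g'_{\sigma(a)}=g_a$, and $\Res$ is the coefficient of
$(z_1\cdots z_n)^{-1}$ in the expansion for $|z_1|\ll\cdots\ll|z_n|$. For degree reasons, this form vanishes on
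series of large order, so it has a finite rank.

The following lemma is the twist used in~\cite[Section 5.3]{BT}, applied to~(\ref{pairing}).

\begin{lem}\label{twist}
The rank of the form~(\ref{pairing}) depends only on $b,\nu$ and $\bv$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{twist}]
\

Let $(\theta',\psi')$ be another datum of the same type. The ratios $\rho_{gh}=\theta'_{gh}/\theta_{gh}$ are units,
$\rho_{gh}(z,w)\rho_{hg}(w,z)=1$, and $\rho_{gg}(0,0)=1$. Order $G$. Set $u_{gh}=\rho_{gh}$ and $u_{hg}=1$ for $g<h$,
and let $u_{gg}$ be the square root of $\rho_{gg}$ with the constant term $1$. Then,
$\rho_{gh}(z,w)=u_{gh}(z,w)/u_{hg}(w,z)$ for all $g,h$. The form of $(\theta',\psi')$ is obtained from that of
$(\theta,\psi)$ by the invertible substitutions
  $$f\mapsto f\prod_{a<c}u_{g_cg_a}(z_c,z_a),\qquad
    f'\mapsto f'\prod_{a<c}u_{g'_ag'_c}(z_a,z_c)^{-1}\prod_a\frac{\psi'_{g'_a}(z_a)}{\psi_{g'_a}(z_a)}.$$
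Indeed, a pair $a<c$ acquires the factor $\rho_{g_cg_a}$ if $\sigma(a)<\sigma(c)$, and the factor $1$ otherwise.
\end{proof}

We define $\F^G_\nu$ to be the generating series of these ranks, in variables indexed by $G$. Its constant
term is $1$. For $G'\subset G$, the series $\F^{G'}_\nu$ is obtained from $\F^G_\nu$ by setting the variables outside
$G'$ to zero. In what follows, $G$ is a set of gaps of a word, and $b_{gh}=\la\gamma_g,\gamma_h\ra$. We write
$\F^G_\nu(y)$ for the result of substituting $y^{\gamma_g}$ for the $g$-th variable.

\subsection{Simple $q$-characters}
\

\begin{prop}\label{local character}
For any $m\in\M$, we have $\chi_q(L(m))=m\cdot\F^{G(\bff)}_{\nu(m)}(y)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{local character}]
\

Let $\psi_i(z)$ be the components of $m$, and let
  $$\theta_{ij}(z,w)=\frac{z-q^{d_ic_{ij}}w}{q^{d_ic_{ij}}z-w}$$
be the $i$-th component of $A_{j,w}^{-1}$. We use the description of the loop weight spaces of $L(m)$ from~\cite{N1},
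see also~\cite[Theorem 2.10]{N2}. Evaluated on the products of generators, which span the shuffle algebra, it reads
as follows. The multiplicity of $m\prod_{a=1}^nA^{-1}_{i_a,x_a}$ in $\chi_q(L(m))$ is the rank of the
form~(\ref{pairing}) built from $\theta_{ij}$ and $\psi_i$. Here $f,f'$ are Laurent polynomials, and the iterated
residues are taken at all orderings of the points $(i_a,x_a)$.

The first of these points must be a pole of some $\psi_i$. Each subsequent one must be such a pole, or a pole of
$\theta$ relative to an earlier point. Hence, only the centers of gaps contribute. The residues depend on finite
jets, and the jets of a Laurent polynomial at finitely many points are arbitrary. So we may replace $f,f'$ by
independent power series at each ordering.

Near the center $(i,p)$ of a gap, use the coordinate $x$ given by $z=q^pe^x$. Then $\psi_i$ has the order $\nu_g(m)$.
Near the centers of $g$ and $h$, the function $\theta_{ij}$ is a unit times the difference of the two coordinates
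raised to the power $\nu_g(y^{\gamma_h})=b_{gh}$. We get a local datum of type $(b,\nu(m))$, and Lemma~\ref{twist} applies.
\end{proof}


\section{Main result}\label{sec main}

From now on, $r>1$. We fix a choice of retained slots.

\subsection{The balanced part of a $q$-character}
\

Let $\ch$ denote the ordinary character of a $U_t(L\sg)$-module.

\begin{thm}\label{main}
Let $M\in\M$ be a dominant monomial.

\noindent
(a) There are balanced monomials $m_1,\ldots,m_s$ ($s\geq0$), with all $m_j^\flat$ dominant, such that
  $$\ct\big(\chi_q(L(M))\big)=\ch L(m_1^\flat)+\cdots+\ch L(m_s^\flat).$$

\noindent
(b) If $M$ is balanced, then $M$ is one of the $m_j$. Moreover, for any $(n_\imath)\in\NN^\Delta$, the total
multiplicity in $\chi_q(L(M))$ of the monomials $My^\beta$ with $\bar\beta=\sum n_\imath\bar\gamma_\imath$ is at least
the multiplicity of the weight $\wt(M)-\sum n_\imath\alpha_\imath$ in $L(M^\flat)$.
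\end{thm}

The proof occupies Sections~\ref{sec KLR} and~\ref{sec wall}.

\begin{rem}
Let $\g$ be of type $B_2$, with the long node $1$. The character
  $$\chi_q(L(Y_{1,0}))=Y_{1,0}+Y_{1,4}^{-1}Y_{2,1}Y_{2,3}+Y_{2,1}Y_{2,5}^{-1}+Y_{1,2}Y_{2,3}^{-1}Y_{2,5}^{-1}+Y_{1,6}^{-1}$$
consists of balanced monomials. Its image under $\ct$ is the character of the sum of the vector and the trivial
representations of $\mathfrak{sl}_4$.
\end{rem}

\subsection{Existence of Langlands duals}
\

\begin{thm}\label{duality}
For any dominant monomial $M\in\Y'_q$, there are a simple $U_t({}^L\widehat\g)$-module $V^L$ and an effective
interpolating character for $(L(M),V^L)$. If $M\in\M$, one can take $V^L=L^\sigma(M^\flat)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{duality}]
\

Assume first that $M\in\M$. Being dominant and balanced, $M$ is a product of the variables over several complete
sets of slots. Each of these sets contains one retained slot $k$, and we replace its variables $Y_{i,p}$ by
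$Y_{i,q^pt^{\xi(k)}}$. This gives a dominant monomial $\wti M\in\Y_{q,t}$, such that $\Pi_q(\wti M)=M$ and
$\Pi_t(\wti M)$ is the folding of $M^\flat$.

Set $\mathsf A_{\imath,n}=\sY_{\imath,n-1}\sY_{\imath,n+1}\prod_{\jmath\sim\imath}\sY_{\jmath,n}^{-1}$. Consider the
product of $\wti A_{i,q^pt^n}$ over the centers $(i,p)$ of a complete set of gaps with the letter $\imath$. The left ends
of these gaps form a complete set of slots, and so do the right ends. Together with~(\ref{root}), this shows that the
product lies in $\Y_{q,t}$, and that $\Pi_t$ takes it to the folding of $\mathsf A_{\imath,n}$.

We count monomials with multiplicities. By Theorem~\ref{main}(b), there is an injection from the monomials
$\mathsf m=M^\flat\prod\mathsf A_{\imath,n}^{-1}$ of $\chi_t(L(M^\flat))$ to the monomials $m=My^\beta$ of $\chi_q(L(M))$
with the following property. The multiset of gaps $\beta$ splits into complete sets, one with the letter $\imath$ for
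each factor $\mathsf A_{\imath,n}^{-1}$. Lift the gaps of this set to $\wti A^{-1}_{i,q^pt^n}$, and lift $M$ to $\wti M$.
We get $\wti m\in\Y_{q,t}$, such that $\Pi_q(\wti m)=m$ and $\Pi_t(\wti m)$ is the folding of $\mathsf m$.
Lift each remaining monomial of $\chi_q(L(M))$ to any $\wti M\prod\wti A_{i,a}^{-1}$ above it, and multiply by $\alpha$.

Let $\wti\chi$ be the sum of all these lifts. Then $\Pi_q(\wti\chi)=\chi_q(L(M))$, while
$\Pi_t(\wti\chi)=\chi^L_t(L^\sigma(M^\flat))$ by Theorem~\ref{folding}. Finally, $\wti\chi\in\mathfrak K$ by~(\ref{K}).

In general, $M=M_0M_1$, where $M_0,M_1$ are balanced monomials for the two choices of $(\kappa_i)$, and
$L(M)\simeq L(M_0)\otimes L(M_1)$, cf.~\cite[Section 3.7]{HL}. The product of the two effective characters is an
effective character for the tensor product of the two duals. Let $V^L$ be the simple subquotient of this tensor product
that contains the highest monomial. It remains to multiply by $\alpha$ the terms that account for the other composition factors.
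\end{proof}

Let $P'$ be the lattice of those weights of $\g$ whose coordinates at the short nodes are divisible by $r$. Following~\cite{FH},
let $\Pi$ divide these coordinates by $r$ on $P'$ and discard all other weights. Let $\chi,\chi^L$ be the ordinary
characters. For a monomial $\wti m$ in the $W_{i,a}^{\pm1}$, the map $\Pi$ takes the weight of $\Pi_q(\wti m)$ to that of
$\Pi_t(\wti m)$. Thus, effectiveness yields~\cite[Conjecture 2.2]{FH} for our modules:

\begin{cor}
Let $M\in\Y'_q$ be a dominant monomial of weight $\lambda$. There is a simple $U_t({}^L\widehat\g)$-module $V^L$ of highest
weight $\Pi(\lambda)$, such that $\Pi(\chi(L(M)))-\chi^L(V^L)$ has non-negative coefficients.
\end{cor}

\subsection{Failure of uniqueness}
\

\begin{prop}\label{nonunique}
In type $B_2$, with the long node $1$, the module $L(Y_{1,0}Y_{1,6})$ is prime. It has two simple Langlands duals, both with
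effective interpolating characters, which are not related by a shift of the spectral parameter.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{nonunique}]
\

The only candidate for a factorization is $L(Y_{1,0})\otimes L(Y_{1,6})$. This product is not simple, since its factors are
dual to each other. Let $\imath,\jmath$ be the letters of $(1,0)$ and $(1,6)$, which are the two ends of $\Delta=A_3$.Normalize $\xi(1,0)=0$. If we retain the slots $(2,p)$ with $p\equiv1\bmod4$, then $M^\flat=\sY_{\imath,0}\sY_{\jmath,4}$.
If we retain those with $p\equiv3\bmod4$, then $M^\flat=\sY_{\imath,0}\sY_{\jmath,2}$. The corresponding simple
$U_t(L\mathfrak{sl}_4)$-modules have dimensions $15$ and $16$. Now apply Theorems~\ref{folding} and~\ref{duality}.
\end{proof}


\section{Realization via KLR algebras}\label{sec KLR}

Here $\bi$ is a finite word in the vertices of an arbitrary graph $\Gamma$ as in Section~\ref{sec basic}.
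For $\ba\in\ZZ^\bi$, we write $X^\ba=\prod X_k^{a_k}$ and $\nu_g(\ba)=\la\gamma_g,\ba\ra$. The notation $\F^G_\nu(X)$ means
that $X^{\gamma_g}$ is substituted for the $g$-th variable.

\subsection{The Feigin map}
\

Orient $\Gamma$, and let $R$ be the direct sum of its KLR algebras~\cite{KL,R}. It is spanned by diagrams of dotted strands
labeled by the vertices. It acts faithfully on a sum of polynomial rings, one for each sequence of labels. A dot acts by the
variable of its strand. A crossing of equal labels acts by a divided difference. Any other crossing acts by a transposition;
if the two labels are joined by an arrow and its tail moves to the left, one also multiplies by
$x_{\mathrm{tail}}-x_{\mathrm{head}}$. All $R$-modules below are finite-dimensional, with nilpotent dots.

For $\ba\in\NN^\bi$, place $a_k$ strands with the label $\imath_k$ in the slot $k$, and denote the set of their variables by
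$\bx_k$. Let $S_\ba=\prod S_{a_k}$, and let $\Pol_\ba$ be the ring of $S_\ba$-invariant polynomials. Let $\se_\ba\in R$ be the
divided power idempotent which projects onto $\Pol_\ba$. The \emph{Feigin map} (see~\cite{B}) is
  $$\Phi_\bi(K):=\sum_{\ba}\dim(\se_\ba K)\,X^\ba.$$

By~\cite{KL}, the characters of $R$-modules obey the shuffle formula and the Serre relations. The former means that $\Phi_\bi$
takes induction products to products. The latter means that $\Phi_\bi(K)$ is the value of a linear functional on
$U(\mathfrak n_\Gamma)$, independent of $\bi$, at the ordered product $\prod_k\mathsf x_{\imath_k}(X_k)$. Here
$\mathfrak n_\Gamma$ is the positive part of the Kac--Moody algebra of $\Gamma$, and $\mathsf x_\imath$ are the one-parameter
subgroups of its generators. These commute for non-adjacent vertices, and satisfy
\begin{equation}\label{Lusztig}
  \mathsf x_\imath(A)\,\mathsf x_\jmath(B)\,\mathsf x_\imath(C)=
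  \mathsf x_\jmath\Big(\frac{BC}{A+C}\Big)\,\mathsf x_\imath(A+C)\,\mathsf x_\jmath\Big(\frac{AB}{A+C}\Big)
  \quad\text{for }\imath\sim\jmath.
\end{equation}

\subsection{Operators attached to gaps}
\

Let $\C$ be the linear category with the objects $\ba\in\NN^\bi$ and the spaces of morphisms $\se_\bb R\se_\ba$. A morphism is
determined by the induced map $\Pol_\ba\to\Pol_\bb$. An $R$-module $K$ gives a $\C$-module $\bigoplus_\ba\se_\ba K$. If $K$ is simple,
then this $\C$-module is simple or zero.

Let $g=(k,k^+)$ be a gap. With $l$ running over the slots between $k$ and $k^+$, set
  $$N^+_g(z)=\prod_{\imath_k\to\imath_l}\ \prod_{x\in\bx_l}(z-x),\qquad
    N^-_g(z)=\prod_{\imath_l\to\imath_k}\ \prod_{x\in\bx_l}(x-z),$$
  $$H_g(z)=\frac{N_g^+(z)N_g^-(z)}{\prod_{x\in\bx_k}(z-x)\prod_{x\in\bx_{k^+}}(x-z)}\in\Pol_\ba((z^{-1})).$$
For $f\in\CC[x]$, define $F_g[f]\colon\Pol_\ba\to\Pol_{\ba+\gamma_g}$ and $E_g[f]\colon\Pol_\ba\to\Pol_{\ba-\gamma_g}$ by
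\begin{align*}
  F_g[f]P&=\sum_{x\in\bx_k}\frac{f(x)N_g^+(x)}{\prod_{x'\in\bx_k\setminus x}(x-x')}\,P(\bx_k\setminus x,\ \bx_{k^+}\cup x),\\
  E_g[f]P&=\sum_{x\in\bx_{k^+}}\frac{f(x)N_g^-(x)}{\prod_{x'\in\bx_{k^+}\setminus x}(x'-x)}\,P(\bx_k\cup x,\ \bx_{k^+}\setminus x).
\end{align*}
These are morphisms of $\C$. Up to a sign, $F_g[f]$ puts $f$ on the first strand of the slot $k^+$ and pulls this strand to the
left end of the slot $k$. The diagram of $E_g[f]$ is the mirror image.

\begin{lem}\label{relations}
There are $\theta_{gh}(z,x)=\pm(z-x)^{b_{gh}}$, with $\theta_{gg}=-1$ and $\theta_{gh}(z,x)\theta_{hg}(x,z)=1$, such that
  $$H_g(z)F_h[f]=F_h[\theta_{gh}(z,\cdot)f]H_g(z),\qquad
    [E_g[f],F_h[f']]=-\delta_{gh}\Res\big(f(z)f'(z)H_g(z)\big).$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{relations}]
\

By~(\ref{gap pairing}), a variable $x$ in the slot $l$ contributes a factor $\pm(z-x)^{\la\gamma_g,e_l\ra}$ to $H_g(z)$. The first
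relation holds with $\theta_{gh}$ equal to the ratio of these factors at the left and the right ends of $h$. This gives
$\theta_{gg}=-1$. If $h$ starts where $g$ ends, then $\theta_{gh}(z,x)=(x-z)^{-1}$ and $\theta_{hg}(x,z)=x-z$. If the letters are adjacent
and the gaps interlace, with $g$ starting first, then these two functions are $x_{\mathrm{tail}}-x_{\mathrm{head}}$ and its inverse.
Up to exchanging $g$ and $h$, in all other cases both are $1$.

In the commutator for $g=h$, the terms which exchange two variables cancel. The remaining terms are the negatives of the residues of
$ff'H_g$ at the variables of $\bx_k\cup\bx_{k^+}$.

For $g\neq h$, we compare the two compositions term by term. If both operators add a variable to the same slot, then the two
denominators agree. If the letters are adjacent, then the two moving strands travel in opposite directions. In either order, they cross
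once if the gaps overlap, and do not cross otherwise. All other factors are plainly the same.
\end{proof}

For $G\subset G(\bi)$, let $\C_G\subset\C$ be the subcategory generated by all $\Pol_\ba$ and by $E_g[f],F_g[f]$ with $g\in G$.

\begin{lem}\label{simple}
A finite-dimensional simple $\C_G$-module $V=\bigoplus V_\ba$, on which the homogeneous polynomials of positive degree are nilpotent, has the
character $X^\ba\F^G_{\nu(\ba)}(X)$ for some $\ba$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{simple}]
\

An invariant polynomial can be moved past $E_g[f]$ or $F_g[f]$ in either direction, which results in a sum of terms of the same form.
Hence, by Lemma~\ref{relations}, the category $\C_G$ is spanned by the products $F\cdots F\cdot P\cdot E\cdots E$.

Choose $0\neq v\in V_\ba$ killed by all $E_g[f]$ and by all homogeneous polynomials of positive degree. Then $H_g(z)v=\pm z^{\nu_g(\ba)}v$.
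The module $V$ is spanned by the vectors $F\cdots Fv$, so $V_\ba=\CC v$. Since $V$ is simple, a vector vanishes if all products of $E$'s
landing in $V_\ba$ kill it. Therefore, the dimension of $V_{\ba+\sum v_g\gamma_g}$ is the rank of the matrix of scalars
  $$E_{g'_1}[f'_1]\cdots E_{g'_n}[f'_n]\,F_{g_n}[f_n]\cdots F_{g_1}[f_1]\,v\in\CC v.$$
Move $E_{g'_n}$ to the right. Its commutator with $F_{g_c}$ produces $H_{g_c}(z_n)$. Moving the latter to $v$ gives a factor
$\theta_{g_cg_a}(z_n,\cdot)$, expanded in $z_n^{-1}$, for each $a<c$. Repeating this, we obtain $(-1)^n$ times the form~(\ref{pairing}) for a local datum
of type $(b,\nu(\ba))$.
\end{proof}

The next result is a version of the generation theorem of~\cite{W} for arbitrary words.

\begin{lem}\label{generation}
We have $\C_{G(\bi)}=\C$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{generation}]
\

By the defining formula, $F_g[f_1]\cdots F_g[f_c]$ is, up to a sign, the following diagram. It puts the polynomial
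$\det(f_a(x_{a'}))/\prod_{a<a'}(x_a-x_{a'})$ on the first $c$ strands of the slot $k^+$, and pulls them in parallel to the left end of the
slot $k$. Such polynomials span all symmetric polynomials. Thus, $\C_{G(\bi)}$ contains these \emph{thick moves} with arbitrary symmetric
polynomials, as well as their mirror images.

Let $0\neq\rho\in\se_\bb R\se_\ba$. By the basis theorem of~\cite{KL}, we can write $\rho=\sum_wP_w\tau_w\se_\ba$. Here $w$ runs over the
label-preserving permutations that are minimal in $wS_\ba$, the element $\tau_w$ is a reduced diagram of $w$, and $P_w$ is a polynomial.
Take $w$ of maximal length with $P_w\neq0$.

On $\Pol_\ba$, the morphism $\rho$ acts as $\sum c_\sigma\sigma$, where $\sigma$ runs over the same set of permutations and the rational
functions $c_\sigma$ are uniquely determined. We have $c_\sigma=0$ if $\sigma$ is longer than $w$, while $c_w$ is $P_w$ times the product of the
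factors contributed by the crossings of $w$. The image of $\rho$ is $S_\bb$-invariant, so $S_\bb$ permutes the terms $c_\sigma\sigma$. It follows
that $w$ is the longest minimal coset representative in $S_\bb wS_\ba$. In other words, the strands with given source and target slots form a
bundle of parallel strands, and any two bundles with the same target cross. It also follows that $P_w$ is symmetric in the variables of each bundle.

Move the bundles which go to the left, in the increasing lexicographic order of the pairs (target, source). Then move those which go to the right,
in the decreasing order. When its turn comes, each bundle is at the appropriate end of its slot, so it can be moved by a sequence of thick moves.
No two strands cross twice, and we obtain a reduced diagram of $w$.

The polynomial $P_w$ is a sum of products of an element of $\Pol_\bb$ and symmetric polynomials of the moving bundles. Hence, $\C_{G(\bi)}$ contains
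an element equal to $P_w\tau_w\se_\ba$ modulo diagrams with fewer crossings. We subtract it from $\rho$ and conclude by induction.
\end{proof}

Taking a composition series over $\C_G$, we deduce from Lemmas~\ref{simple} and~\ref{generation}:

\begin{prop}\label{Feigin}
(a) For any $R$-module $K$ and any $G\subset G(\bi)$, the polynomial $\Phi_\bi(K)$ is a sum of terms $X^\ba\F^G_{\nu(\ba)}(X)$.

\noindent
(b) If $K$ is simple and $G=G(\bi)$, then this sum has at most one term.
\end{prop}

\subsection{Framing}
\

To obtain all vectors $\nu$, we enlarge $\Gamma$ by a vertex $\phi_l$ for each slot $l$, joined only to $\imath_l$. The \emph{framed word}
$\wti\bi$ is obtained by inserting the letter $\phi_l$ right after the slot $l$, for every $l$.

Suppose that the slots $k,k+1,k+2$ have the letters $\imath,\jmath,\imath$ with $\imath\sim\jmath$. Then, we also consider the framed word
\emph{adapted to $k$}. In it, $\phi_k$ is omitted, and $\phi_{k+1}$ is placed right after the slot $k+2$. Thus, the three slots stay consecutive.
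In both cases, the new letters occur at most once, so $G(\wti\bi)=G(\bi)$.

\begin{prop}\label{existence}
For either kind of framed word and any $\nu\in\ZZ^{G(\bi)}$, there is a simple module $K$ such that
$\Phi_{\wti\bi}(K)=X^\ba\F^{G(\bi)}_\nu(X)$ and $\nu(\ba)=\nu$. In particular, $\F^{G(\bi)}_\nu$ is a polynomial.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{existence}]
\

Order the monomials lexicographically, reading the exponents from the right. Then $X^\ba$ is the leading monomial of $X^\ba\F^{G(\bi)}_\nu(X)$. Let $\Sigma$
be the set of all $\nu(\ba)$ such that $X^\ba$ is the leading monomial of some $\Phi_{\wti\bi}(K)$. Passing to a composition factor, we may take $K$ to
be simple. By Proposition~\ref{Feigin}(b), it suffices to prove that $\Sigma=\ZZ^{G(\bi)}$.

The set $\Sigma$ is closed under addition, due to the induction product. Let $\{\delta_g\}$ be the standard basis of $\ZZ^{G(\bi)}$. By descending induction on
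the right end of $g$, it is enough to find vectors $\delta_g+\cdots$ and $-\delta_g+\cdots$ in $\Sigma$, where the dots involve only gaps which end to the right of $g$.

A sequence of distinct vertices, with consecutive ones adjacent, supports a one-dimensional module on which all dots and crossings vanish. Let $g=(l',l)$.
The module $(\phi_{l'})$ gives $\delta_g$. The module $(\imath_l,\phi_l)$ gives $-\delta_g+\sum_h\delta_h$, where $h$ runs over the gaps which contain $l$ and have a
letter adjacent to $\imath_l$. This settles the first kind of framed word.

In the adapted word, two of these modules are missing. To replace $(\phi_k)$, take $(\jmath,\phi_{k+1})$, and add $\delta_g$ if some gap $g$ ends at $k+1$. The
result is $\delta_{(k,k+2)}+\cdots$. To replace $(\imath,\phi_k)$, take $(\imath,\jmath,\phi_{k+1})$. Its leading monomial occupies the slots $k$, $k+1$, and that of
$\phi_{k+1}$. So it gives $-\delta_g+\cdots$ for the gap $g$ which ends at $k$.
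\end{proof}


\section{Wall-crossing}\label{sec wall}

We now pass from the word $\bff$ to its subword $\bc$, and keep track of both positivity and the map $\ct$.

\subsection{Charts and moves}
\

A \emph{chart} is a finite word $\bj$ in $\Delta$ with an embedding $\ZZ^\bj\subset\ZZ^\bff$ that preserves the content and the skew form. Then
$Q_\bj\subset Q$, so $y^{\gamma_g}$ and $\nu_g(m)$ are defined for all $g\in G(\bj)$. Any finite subword of $\bff$ is a chart.

\begin{defn}
For $G\subset G(\bj)$, an element of $\ZZ[\M]$ is \emph{$G$-positive} if it is a finite sum of terms $m\cdot\F^G_{\nu(m)}(y)$ with $m\in\M$.
\end{defn}

By Propositions~\ref{existence} and~\ref{Feigin}(a), a $G(\bj)$-positive element is $G$-positive for every $G\subset G(\bj)$.
For $0\neq\gamma\in Q$ and $\varepsilon=\pm1$, define an automorphism of the fraction field of $\ZZ[\M]$ by
  $$\sS^\varepsilon_\gamma(m):=m\,(1+y^{\varepsilon\gamma})^{\la\gamma,m\ra}.$$
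We use three moves on charts. Below, $a,b,c$ are the basis vectors of the slots involved.

\noindent
$\bullet$ \emph{Commutation.}
Exchange two consecutive slots with distinct non-adjacent letters. The operator of this move is the identity.

\noindent
$\bullet$ \emph{Braid move of sign $\varepsilon$.}
Let three consecutive slots $(a,b,c)$ have the letters $\imath,\jmath,\imath$ with $\imath\sim\jmath$, and set $\gamma=a-c$. Replace them by three slots with the
letters $\jmath,\imath,\jmath$ and the vectors
  $$(b,\ c,\ b+\gamma)\ \text{ if }\varepsilon=1,\qquad (b-\gamma,\ a,\ b)\ \text{ if }\varepsilon=-1.$$
The operator is $\sS^\varepsilon_\gamma$. The result is a chart, as one checks using $\la a,b\ra=\la b,c\ra=\frac12$ and $\la a,c\ra=-1$.

\noindent
$\bullet$ \emph{Contraction.}
If two consecutive slots $(a,c)$ have the same letter, remove the first one. The operator is $\sS^{1}_{a-c}$.

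\begin{prop}\label{moves}
If a move takes $\bj$ to $\bj'$, then its operator takes $G(\bj)$-positive elements to $G(\bj')$-positive elements.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{moves}]
\

A commutation does not change the vectors $\gamma_g$. For a braid move, let $\wti\bj$ be the adapted framed word, and apply the same move to it. For a contraction, let
$\wti\bj$ be the ordinary framed word. It has the letters $\imath,\phi,\imath$ at the place in question, and we apply the braid move of sign $1$ to them. In both cases, we
get a word $\wti\bj'$ whose letters from $\Delta$ form the chart $\bj'$. We identify $\ZZ^{\wti\bj'}$ with $\ZZ^{\wti\bj}$ by the formulas of the move.

Define $\sS(X^\ba)=X^\ba(1+X^{\varepsilon\gamma})^{\la\gamma,\ba\ra}$. If $A,B,C$ are the variables of the three old slots, then the three arguments in the right-hand side
of~(\ref{Lusztig}) are the images under $\sS^{-1}$ of the variables of the three new slots. All other variables are fixed by $\sS$. Therefore,
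$\sS(\Phi_{\wti\bj}(K))=\Phi_{\wti\bj'}(K)$ for every module $K$.

Given $m\in\M$, choose $K$ and $\ba$ as in Proposition~\ref{existence} for $\nu=\nu(m)$. By Proposition~\ref{Feigin}(a),
\begin{equation}\label{transfer}
  \sS\big(X^\ba\F^{G(\bj)}_{\nu(\ba)}(X)\big)=\sum_{\ba'}X^{\ba'}\F^{G(\bj')}_{\nu(\ba')}(X).
\end{equation}
All exponents here have the same content, so they lie in $\ba+Q_{\wti\bj}=\ba+Q_\bj$. The substitution $X^{\ba+\beta}\mapsto my^\beta$ preserves the pairing with $Q_\bj$, which
contains both $\gamma$ and $Q_{\bj'}$. Applying it to~(\ref{transfer}) gives the claim.
\end{proof}

\subsection{Deleting a slot}
\

\begin{prop}\label{deletion}
For each slot $k$ of $\bff$, there is a sequence of moves that takes the subword $[k,k+\ell]$ to the subword $[k+1,k+\ell]$, with its standard basis vectors. All operators
$\sS^\varepsilon_\gamma$ of these moves have $\varepsilon\gamma\in Q^+$.
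\end{prop}

\begin{proof}[Proof of Proposition~\ref{deletion}]
\

By Proposition~\ref{reduced}, the letters of $[k,k+\ell-1]$ and of $[k+1,k+\ell]$ form two reduced words for $w_0$. Choose a sequence of commutations and braid moves from the first to the second,
and apply it inside $[k,k+\ell]$. Under a braid move at the gap $g$, the vectors of the gaps change as follows:
  $$\gamma_g\mapsto-\gamma_g,\qquad \gamma_h\mapsto\gamma_h+\max(\varepsilon\la\gamma_g,\gamma_h\ra,0)\,\gamma_g\quad(h\neq g).$$
If $\varepsilon$ is the sign of $\gamma_g$, this is the recursion for the $c$-vectors of a cluster algebra with a skew-symmetric exchange matrix~\cite{NZ}. By the sign-coherence
theorem~\cite{DWZ}, each $c$-vector is a non-negative or a non-positive combination of the initial ones. So, at every step, we can and do choose $\varepsilon$ with $\varepsilon\gamma_g\in Q^+$.

We arrive at a chart with the vectors $e'_{k+1},\ldots,e'_{k+\ell},e_{k+\ell}$, whose last two letters coincide. We claim that
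\begin{equation}\label{claim}
  e'_l=e_l\ \text{ for }k<l<k+\ell,\qquad e'_{k+\ell}-e_{k+\ell}\in Q^+.
\end{equation}
Once this is known, a contraction of the last two slots completes the proof.

Applying~(\ref{Lusztig}) along our sequence, we get rational functions $X'_l$ such that
\begin{equation}\label{factorization}
  \mathsf x_{\imath_k}(X_k)\cdots\mathsf x_{\imath_{k+\ell-1}}(X_{k+\ell-1})=
  \mathsf x_{\imath_{k+1}}(X'_{k+1})\cdots\mathsf x_{\imath_{k+\ell}}(X'_{k+\ell}).
\end{equation}
By induction and our choice of signs, $X'_l=X^{e'_l}U_l$, where $U_l$ is a ratio of two polynomials with the constant term $1$ in the initial $X^{\gamma_g}$. These involve $X_k$ only
in non-negative powers.

Let $\mathsf G$ be the simply connected group of $\sg$, with the unipotent subgroup $\mathsf N$ and the opposite Borel subgroup $\mathsf B_-$. Set $\jmath=\imath_{k+\ell}$ and $v=w_0s_\jmath$.
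The first $\ell-1$ factors in the right-hand side of~(\ref{factorization}) give an open embedding of $(\CC^\times)^{\ell-1}$ into $\mathsf N\cap\mathsf B_-v\mathsf B_-$, see~\cite{BZ}.
The multiplication $\mathsf B_-v\mathsf B_-\times\mathsf x_\jmath(\CC)\to\mathsf G$ is an open embedding as well. So the right-hand side of~(\ref{factorization}) is an open embedding of
$(\CC^\times)^{\ell-1}\times\CC$ into $\mathsf N$. Hence, the functions $X'_l$ are regular at a general point of $\{X_k=0\}$. There, $X'_l=X_l$ for $l<k+\ell$, and $X'_{k+\ell}=0$.

The restriction of $U_l$ to $X_k=0$ still has the constant term $1$. This implies $e'_l=e_l$ for $l<k+\ell$. It also implies that $e'_{k+\ell}$ has a positive coefficient at the leftmost vector $e_k$.
Thus, the $c$-vector $e'_{k+\ell}-e_{k+\ell}$ is not in $-Q^+$, which proves~(\ref{claim}).
\end{proof}

Let $\Theta_k$ be the composition of the operators of these moves. We choose the sequences compatibly with the shift $T$. For a finite interval $J$ of slots, let $\Theta_J$ be the composition of
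$\Theta_k$ over the non-retained $k\in J$, with the leftmost slot treated first. When a slot $k$ is treated, the slots from $k$ onwards are intact. Hence, Propositions~\ref{moves} and~\ref{deletion} imply:

\begin{cor}\label{sweep}
Let $\bj$ be a finite segment of $\bff$ which contains $J$ and the next $\ell$ slots. Let $\bj'$ be obtained from $\bj$ by removing the non-retained slots of $J$. Then, $\Theta_J$ takes
$G(\bj)$-positive elements to $G(\bj')$-positive elements.
\end{cor}

\subsection{Invariance of the balanced part}
\

Fix $M\in\M$. Let $\R$ be the space of series $\sum_{\beta\in Q^+}c_\beta My^\beta$, with $c_\beta\in\QQ$ and finitely many terms of each height. All $\Theta_k$ act on $\R$ and preserve the coefficient of $M$.
We refine $\ct$ to a map on $\R$, with values in formal series:
  $$\CT(My^\beta):=\begin{cases} e^{\bar\beta} & \text{if } My^\beta\text{ is balanced},\\ 0 & \text{otherwise}.\end{cases}$$

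\begin{lem}\label{invariance}
Let $P\in\R$. As $J$ exhausts all slots, each height component of $\Theta_JP$ stabilizes. The limit $\Theta P\in\R$ satisfies $\CT(\Theta P)=\CT(P)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{invariance}]
\

For $0\neq\gamma\in Q^+$, set $D_\gamma(m)=\la\gamma,m\ra\,my^\gamma$. Then
  $$[D_\gamma,D_{\gamma'}]=\la\gamma,\gamma'\ra D_{\gamma+\gamma'},\qquad
    \sS^{\varepsilon}_{\varepsilon\gamma}=\exp\Big(\varepsilon\sum_{n\geq1}\frac{(-1)^{n-1}}{n^2}D_{n\gamma}\Big).$$
The Campbell--Hausdorff formula gives $\Theta_J=\exp(\sum_\gamma c^J_\gamma D_\gamma)$.

A bracket contributing to $c^J_\gamma$ involves vectors of $Q^+$ whose sum is $\gamma$. So it comes only from those $\Theta_k$ whose window $[k,k+\ell]$ contains a gap of $\gamma$. Thus,
$c^J_\gamma$ stabilizes to a number $c_\gamma$, and $c_{T\gamma}=c_\gamma$. Moreover, distant gaps are orthogonal. Hence, if $c^J_\gamma\neq0$, then the diameter of the support of $\gamma$ is bounded in terms of
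its height, uniformly in $J$. In each height, such $\gamma$ form finitely many $T$-orbits, and only finitely many of them pair non-trivially with a given monomial. It follows that $D=\sum c_\gamma D_\gamma$ acts
on $\R$, and that $\Theta_JP$ stabilizes to $\exp(D)P$.

It remains to prove that $\CT\circ D=0$. Let $m=My^\beta$. The contribution of the $T$-orbit of $\gamma$ to $\CT(Dm)$ is
  $$c_\gamma\Big(\sum_{s\in\ZZ}\la T^s\gamma,m\ra\Big)\CT(my^\gamma).$$
It vanishes unless $my^\gamma$ is balanced. In that case,~(\ref{balanced}) gives
  $$\sum_s\la T^s\gamma,m\ra=-\sum_s\la T^s\gamma,\gamma\ra.$$
The last sum is zero, because the form is skew-symmetric and $T$-invariant.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\

Let $P=\chi_q(L(M))$. By~(\ref{flat}) and Proposition~\ref{local character} for $\sg$, the series $\F^{G(\bc)}_{\nu(m)}$ is the $t$-character of $L(m^\flat)$ divided by $m^\flat$. In particular, it has finitely many terms
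of each degree. Its constant term is $1$, so there is a unique expansion
\begin{equation}\label{expansion}
  \Theta P=\sum_{m\in My^{Q^+}}c_m\cdot m\,\F^{G(\bc)}_{\nu(m)}(y),
\end{equation}
with finitely many $m$ of each height and with $c_M=1$. The same uniqueness holds with any subset of $G(\bc)$ in place of $G(\bc)$.

We claim that all $c_m\in\NN$. Fix $d\geq0$ and work modulo the terms of height greater than $d$. The right-hand side of~(\ref{expansion}) then involves only a finite set $G$ of gaps of $\bc$, so we may replace $G(\bc)$ by $G$.
Take $J$ which contains the gaps of $G$ and satisfies $\Theta_JP\equiv\Theta P$. By Proposition~\ref{local character}, the element $P$ is $G(\bj)$-positive for every sufficiently large segment $\bj$ of $\bff$.
By Corollary~\ref{sweep}, the element $\Theta_JP$ is $G(\bj')$-positive. Since $G\subset G(\bj')$, it is also $G$-positive. By uniqueness, $c_m\in\NN$ for all $m$ of height at most $d$. This proves the claim.

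Due to~(\ref{root}), the monomials of $m\,\F^{G(\bc)}_{\nu(m)}(y)$ are all balanced if $m$ is, and none of them is balanced otherwise. Apply $\CT$ to~(\ref{expansion}). By Lemma~\ref{invariance}, we obtain
  $$\CT(P)=\sum_{m=My^\beta\ \mathrm{balanced}}c_m\sum_{(n_\imath)\in\NN^\Delta}
    \dim L(m^\flat)_{\wt(m)-\sum n_\imath\alpha_\imath}\cdot e^{\bar\beta+\sum n_\imath\bar\gamma_\imath}.$$
The left-hand side is a finite sum, and all terms in the right-hand side are non-negative. Therefore, only finitely many balanced $m$ have $c_m\neq0$. For each of them, $L(m^\flat)$ is finite-dimensional, that is, $m^\flat$ is dominant.

The weight of a balanced monomial $My^\beta$ depends only on $\bar\beta$. Replacing $e^{\bar\beta}$ by $e^{\wt(My^\beta)}$ in the last formula gives part (a). Its summand $m=M$ gives part (b). \qed


\end{document}
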